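\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\ga}{\mathsf a}
\newcommand{\gb}{\mathsf b}
\newcommand{\gc}{\mathsf c}
\newcommand{\gx}{\mathsf x}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Sphere homeomorphisms without Sobolev homeomorphic extensions]{H\"older homeomorphisms of spheres without Sobolev homeomorphic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

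\begin{abstract}
Let $n\ge7$. We construct a self-homeomorphism of $\Sp^{n-1}$ that is H\"older continuous with every exponent less than one, but has no homeomorphic extension to the unit ball in $W^{1,p}$ for any $p>n-2$. It lies in the trace space of $W^{1,p}$ for every finite $p$. Hence the homeomorphic trace theorems known in the plane, with or without weights, fail in high dimensions. In particular they fail for the conformal energy.
\end{abstract}
\maketitle

\section{Introduction}

Let $\B$ be the unit ball of $\R^n$ and let $\varphi:\Sp^{n-1}\to\Sp^{n-1}$ be a homeomorphism. By Gagliardo \cite{Ga}, $\varphi$ is the trace of a map in $W^{1,p}(\B,\R^n)$, $1<p<\infty$, exactly when
\begin{equation}\label{trace}
\int_{\Sp^{n-1}}\int_{\Sp^{n-1}}\frac{|\varphi(\xi)-\varphi(\eta)|^p}{|\xi-\eta|^{n-2+p}}\,d\xi\,d\eta<\infty .
\end{equation}
The Sobolev homeomorphic extension problem asks whether this map can be chosen to be a homeomorphism of $\ol\B$. The answer decides whether the boundary value problems of nonlinear elasticity and geometric function theory have any admissible deformation.

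For $n=2$ the answer is yes, because the harmonic extension is injective by the Rad\'o--Kneser--Choquet theorem. Much more is known in the plane. With $\delta(x)=1-|x|$, set
\[
I_1(p,\alpha,\lambda,h)=\int_\B|Dh|^p\delta^\alpha\log^\lambda(2\delta^{-1}),\qquad
I_2(p,\alpha,\lambda,h)=\int_\B|Dh|^p\log^\lambda(e+|Dh|)\,\delta^\alpha .
\]
Xu \cite{Xu}, following \cite{KWX}, controlled these energies of a diffeomorphic extension by weighted versions of \eqref{trace}, for all internal chord-arc targets. For arbitrary Jordan targets the unweighted problem was solved by Koski, Onninen and Xu \cite{KOX} when $p>1$, and by Koskela, Li, Zhou and Zhu \cite{KLZZ} when $p=1$.

For $n\ge3$ the harmonic extension need not be injective \cite{La}. Hencl, Koski and Onninen \cite{HKO} posed the problem for $n=3$. For $p>2$ they rewrote \eqref{trace} as a sum involving the diameters of the images of dyadic squares, and they constructed a homeomorphic extension when the sum converges with perimeters in place of diameters. Two further facts speak for a positive answer in all dimensions when $p$ is large. Every Lipschitz $\varphi$ has a Lipschitz homeomorphic extension, and every quasisymmetric $\varphi$ has a quasiconformal extension by Tukia and V\"ais\"al\"a \cite{TV}. We know of no earlier counterexample with $p>n-1$ in any dimension. We prove the following.

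\begin{theorem}\label{main}
Let $n\ge7$. There is an orientation-preserving homeomorphism $\varphi:\Sp^{n-1}\to\Sp^{n-1}$ with the following properties.
\begin{enumerate}
\item $\varphi$ is $s$-H\"older continuous for every $s<1$, and it is a $C^\infty$-diffeomorphism outside one point. In particular \eqref{trace} holds for all $1<p<\infty$.
\item If a homeomorphism $h:\ol\B\to\ol\B$ extends $\varphi$ and $h\in W^{1,p}_{\rm loc}(\B,\R^n)$ for some $p>n-2$, then
\[
\int_\B|Dh(x)|^{n-2}\,dx=\infty .
\]
\end{enumerate}
Thus $\varphi$ has no homeomorphic extension in $W^{1,p}(\B,\R^n)$ for any $p>n-2$.
\end{theorem}

The same $\varphi$ rules out analogues of the weighted estimates of \cite{Xu}, and its inverse has no extension with integrable inner distortion; see Examples \ref{ex:weight} and \ref{ex:dist}. The H\"older range in (1) is optimal by Example \ref{ex:radial}. Theorem \ref{main} says nothing about the dimensions $4\le n\le6$, nor about the exponents $p\le n-2$.

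The obstruction is the difference between spanning a loop by a disk and by a surface of arbitrary genus. Under a homeomorphism $h$ the preimages of disks are disks, and $\int|Dh|^{n-2}$ controls their average area. We make $\varphi^{-1}$ carry many small circles to loops that resemble the commutator of $\ga^M$ and $\gb^M$ in a plane with two holes. Such loops bound no disk of small area. Most of the work goes into making $\varphi$ almost Lipschitz on the complement of these loops.

Several ingredients have a history. We use a higher-dimensional form of Bing doubling \cite{Bi,Da}, a subdivision related to Blankinship's necklaces \cite{Bl}, and metrics of the kind used by Semmes \cite{Se}. Nested shells of low rank go back to Kaufman \cite{Ka}. Lemma \ref{lem:grid} is a quantitative general position argument in the manner of Gromov and Guth \cite{GG}. Intersections with spanning disks obstruct good parametrizations in \cite{FSk,PW}, see also \cite{FS}, and Nie \cite{Nie} relates the area of null-homotopies to word norms in free groups.

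Section 2 contains the topological tools. We prove Theorem \ref{main} in Section 3 and give the examples in Section 4.

\section{Preliminaries}

From now on $n\ge7$, $m=n-1$ and $d=n-3$. We write $\D$ for the unit disk, $\Lip f$ for the Lipschitz constant and $[f]_s$ for the $s$-H\"older seminorm. All maps in our constructions are smooth. Manifolds may have corners, and Riemannian metrics may jump across hypersurfaces. We freely use general position, isotopy extension, and uniqueness of collars and tubular neighborhoods \cite{Hi}. We also use the \emph{disk theorem} \cite{Pa}: two orientation-preserving embeddings of a finite disjoint union of closed $k$-balls in a connected oriented $k$-manifold without boundary, $k\ge2$, differ by a compactly supported isotopy.

A \emph{collapse} of a manifold is the end $\kappa_1$ of a smooth family of self-maps $\kappa_t$ such that $\kappa_0=\mathrm{id}$, $\kappa_t$ is a diffeomorphism for $t<1$, and all $\kappa_t$ are the identity outside one compact set.

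An embedding $E$ between Riemannian manifolds of equal dimension is \emph{$L$-co-Lipschitz} if $|\xi|\le L|DE\,\xi|$ for all tangent vectors $\xi$. We denote by $E_*f$ the function $f\circ E^{-1}$ extended by zero.

\begin{lemma}\label{lem:glue}
Let $E_i:M_i\to M$ be finitely many $L$-co-Lipschitz embeddings with disjoint images, and let $f_i$ be compactly supported in the interior of $M_i$. Then $[\sum E_{i*}f_i]_s\le2L^s\max[f_i]_s$.
\end{lemma}

\begin{proof}
Join two points of $M$ by a path. If it stays in one image, lift it by $E_i^{-1}$, which multiplies its length by at most $L$. Otherwise the sum vanishes somewhere on the path. Then lift the parts between each endpoint and the nearest zero.
\end{proof}

\subsection{Thickened disks and annuli}
Let $Q\subset\R^d$ be a bounded convex open neighborhood of $0$. We consider compact $m$-manifolds $P$ with finitely many disjoint copies of $\Sp^1\times\ol Q$ in the boundary, called \emph{ports}. If $S$ is a planar surface, the ports of $S\times\ol Q$ are the components of $\partial S\times\ol Q$. An embedding $E$ of $P$, or of a neighborhood of the ports, is \emph{proper} in an open set $M\subset\R^m$ if $E^{-1}(M)$ is the complement of the ports. An embedding of a part of $\R^m$ into $\R^m$ is \emph{untwisted} if its derivative is null-homotopic as a map into $GL^+(m)$. This property passes to restrictions, inverses and compositions.

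\begin{lemma}\label{lem:unknot}
Let $S$ be a finite disjoint union of disks and let $M\subset\R^m$ be open and contractible. If two proper embeddings $E,E'$ of $S\times\ol Q$ in $M$ agree near the ports, then $\Psi\circ E=E'$ for some compactly supported diffeomorphism $\Psi$ of $M$.
\end{lemma}

\begin{proof}
The cores $E|_{S\times0}$ and $E'|_{S\times 0}$ are homotopic relative to a neighborhood of $\partial S$. Since $m\ge6$, a generic homotopy is an isotopy, so we may assume that the cores agree. By the relative uniqueness of tubular neighborhoods, after a further isotopy $E$ and $E'$ differ by a family of linear maps $S\to GL^+(d)$ that is the identity near $\partial S$. This family is null-homotopic relative to $\partial S$, because $\pi_2GL^+(d)=0$.
\end{proof}

\begin{lemma}\label{lem:annuli}
Let $S$ be a finite disjoint union of planar annuli, and let $E$ be an untwisted proper embedding in $M$ of a neighborhood of the ports of $S\times\ol Q$. If the two ends of each annulus are freely homotopic in $M$, then some proper embedding of $S\times\ol Q$ agrees with $E$ near the ports.
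\end{lemma}

\begin{proof}
By general position the cores extend to disjoint embedded annuli. The obstruction to extending the normal framing over an annulus lies in $\pi_1GL^+(d)$. Its image in $\pi_1GL^+(m)$ is the difference of the classes of $DE$ at the two ends, which is zero. Since $d\ge3$, the obstruction vanishes. Now shrink the factor $\ol Q$ gradually near the ports, and use a thin tubular neighborhood elsewhere.
\end{proof}

A \emph{block} is a handlebody $P\subset\R^m$, that is, a regular neighborhood of a connected graph, with ports that have untwisted product collars.

\begin{lemma}\label{lem:block}
Let $E$ be an untwisted proper embedding, in a connected open set $M$, of a neighborhood of the ports of a block $P$. Suppose that some homomorphism $\pi_1P\to\pi_1M$ takes the conjugacy class of each port to that of its image. Then some proper embedding of $P$ in $M$ agrees with $E$ near the ports.
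\end{lemma}

\begin{proof}
Remove thin collars of the ports. The remainder $P'$ is a copy of $P$. Embed its graph in $M$ so as to realize the homomorphism, and thicken to an orientation-preserving embedding of $P'$. By adding full twists to $1$-handles we make it untwisted. Deleting its image does not change $\pi_1M$, so Lemma \ref{lem:annuli} lets us put the collars back.
\end{proof}

\subsection{Towers}
Write the points of $\R^m$ as $(\zeta,z)$ with $\zeta\in\R^2$ and $z=(v,y)\in\R^2\times\R^{d-2}$. Fix a smooth even convex function $\mu\ge0$ that vanishes exactly on $[-1,1]$, and set
\[
r=\mu(v_1)+v_2^2,\qquad Q_t=\{r<t\}\times(-t,t)^{d-2},\qquad Q=Q_4,\qquad H=\D\times Q .
\]
Let $\G$ be the group of compactly supported diffeomorphisms of $H$. We define three orientation-preserving embeddings $\tau_+,\tau_-,\tau_0$ of a neighborhood of $\ol\D\times\R^d$ into $\{|\zeta|<1/4\}$. All three act as the identity on the factor $y$.

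Take a \emph{clasp} in $\{|\zeta|<1/4\}\times\R$. It consists of two disjoint lines that are hooked once and are vertical outside $\{|v_1|<1\}$, one with both ends at $+\infty$ and the other with both ends at $-\infty$. Thicken them to disjoint embeddings of $\ol\D\times\R$ that preserve $\{|v_1|\le1\}$ and send the coordinate $v_1$ to $\pm|v_1|$ when $|v_1|\ge1$. Their products with the identity in $(v_2,y)$ are $\tau_\pm$.

Next fix an integer $N\ge2$. Take the $(N,1)$ torus knot in $\{|\zeta|<1/4\}\times\{r=1\}$ that winds $N$ times around the second factor. It is unknotted in the boundary of the $4$-ball $\{|\zeta|\le1/4\}\times\{r\le1\}$. Push a spanning disk into this ball, thicken it, and continue as a product over $\{r\ge1\}$. This gives $\tau_0$, which preserves the set $\{r\le1\}$ and preserves the function $r$ outside it.

Each $\tau$ preserves $\max\{r,1\}$ and $y$. Hence it preserves $\ol H$ and the condition $z\in Q_t$ for every $t>1$. Set
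\[
P_B=\ol H\setminus\big(\tau_+(\D\times\ol Q)\cup\tau_-(\D\times\ol Q)\big),\qquad P_W=\ol H\setminus\tau_0(\D\times\ol Q),\qquad P_C=\ol H .
\]
These have the \emph{outer port} $\Sp^1\times\ol Q$ and, respectively, two, one and no \emph{inner ports} $\tau(\Sp^1\times\ol Q)$. All three are blocks. Indeed, a clasp can be unhooked by moving its ends, so its exterior is a handlebody of genus two. By the Wirtinger presentation, $\pi_1P_B$ is freely generated by the classes $\ga,\gb$ of the inner ports, and the outer port is a commutator $\gc$ of $\ga^{\pm1}$ and $\gb^{\pm1}$. The exterior of a boundary-parallel disk in the $4$-ball is $\Sp^1\times B^3$. Thus $\pi_1P_W$ is generated by the inner port, and with a suitable orientation of the disk the outer port is its $N$th power.

For integers $j,l\ge0$ we define the \emph{tower metric} $g_{j,l}$ on $H$ recursively. The metric $g_{0,0}$ is Euclidean. For $l\ge1$, $g_{0,l}$ is Euclidean on $P_W$ and equals $\tau_{0*}g_{0,l-1}$ on $\tau_0(H)$. For $j\ge1$, $g_{j,l}$ is Euclidean on $P_B$ and equals $\tau_{\pm*}g_{j-1,l}$ on $\tau_\pm(H)$. So $(H,g_{j,l})$ is a tree of isometric copies of the three blocks, with $j$ levels of $P_B$, then $l$ levels of $P_W$, and finally copies of $P_C$.

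\subsection{Packing a tower into itself}

\begin{lemma}\label{lem:grid}
Let $X^*$ be the set of points of $\R^m$ with at least three coordinates in $\frac12+\Z$. For all $q\ge1$ and $\delta>0$ there are orientation-preserving diffeomorphisms $e_1,\dots,e_q$ of $\R^m$ that move points by at most $C$, are $Cq^{1/d}$-co-Lipschitz, and map $\{x:\dist(x,X^*)\ge\delta\}$ onto disjoint sets. Here $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Let $X$ be the $2$-skeleton of the grid $\Z^m$. Choose a prime $K>m$ with $q\le K^d\le Cq$. There are $K^d$ vectors $a\in\{0,\dots,K-1\}^m$ with $\sum a_i\equiv\sum ia_i\equiv0$ modulo $K$, and any $m-2$ coordinates of such a vector determine the other two. Hence each coordinate $2$-plane of the grid $K^{-1}\Z^m$ lies in exactly one of the translates $X_a=X+a/K$.

We separate these translates. Dilate by $K$, so that the fine cubes $R$ have unit size and each doubled cube $2R$ meets a bounded number of the $X_a$. Color the cubes periodically with $10^m$ colors, and treat the colors in turn. For each cube $R$ of the $i$th color and each $X_a$ that meets $2R$, perturb the current image of $X_a$ by $x\mapsto x+\psi_R(x)\xi_{a,R}$. Here $\psi_R$ is a standard cutoff equal to one on $3R$ and supported in $4R$, and $|\xi_{a,R}|\le\varepsilon_i$. This translates the current image of $X_a\cap2R$ rigidly. The difference set of two such pieces is a Lipschitz image of boundedly many $4$-cubes, so its $\varepsilon$-neighborhood has volume at most $C\varepsilon^{m-4}$. We can therefore choose the $\xi_{a,R}$ one at a time so that the pieces become $\varepsilon_i'$ apart, where $0<\varepsilon_i'\le\varepsilon_i$ depends only on $\varepsilon_i$ and $m$. Take $\varepsilon_1$ small and $\varepsilon_{i+1}=\varepsilon_i'/10$. Then the later colors destroy at most half of this separation.

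Undoing the dilation, we obtain $2$-bi-Lipschitz diffeomorphisms $\Phi_a$ close to the identity such that the sets $\Phi_a(X_a)$ are $c/K$ apart, with $c=c(m)>0$. If $\dist(x,X^*)\ge\delta$, then at most two coordinates of $x$ are within $\delta/2$ of $\frac12+\Z$. Contract all coordinates periodically towards the integers. This gives a $CK$-co-Lipschitz diffeomorphism $\kappa$ that maps these points into the $c/(10K)$-neighborhood of $X$. The maps $x\mapsto\Phi_a(\kappa(x)+a/K)$ are as required.
\end{proof}

\begin{lemma}\label{lem:pack}
Let $f_1,\dots,f_q:\ol Q\to Q_2$ be orientation-preserving embeddings with disjoint images. For all $j,l$ there is $\Psi\in\G$, supported in $\D\times Q_2$, such that the self-embeddings
\[
E_i(\zeta,z)=\Psi^{-1}(\zeta,f_i(z))
\]
of $(H,g_{j,l})$ are $C'$-co-Lipschitz, and are $Cq^{1/d}$-co-Lipschitz on $\{|\zeta|\le3/4\}$. Here $C$ depends only on $m$ and $N$, and $C'$ depends also on the $f_i$. Neither depends on $j$ or $l$.
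\end{lemma}

\begin{proof}
We call the part $\{|\zeta|\ge1/2\}$ of a block its collar. Lemma \ref{lem:block} will be applied to the blocks with their collars removed.

\emph{Step 1.} By that lemma each of the three blocks has an embedding in $\R^m$ that is the identity on the collar and equals $\tau^{-1}$ plus an integer vector near each inner port. Integer translates of these embeddings fit together to an immersion $\iota:\ol H\to\R^m$. It has finitely many local forms. So it is locally bi-Lipschitz with respect to $g_{j,l}$, uniformly in $j$ and $l$. For the same reason there is $\varepsilon\in(0,1/100)$, independent of $j$ and $l$, such that each $x\in\{|\zeta|\le7/8\}\times\ol{Q_{3/2}}$ has a neighborhood in $\D\times Q_2$ that $\iota$ maps diffeomorphically onto $B(\iota(x),\varepsilon)$.

\emph{Step 2.} Shrink the grid of Lemma \ref{lem:grid} by an integer factor, so that the $e_i$ move points by less than $\varepsilon$. Since $\dim X^*=m-3$, we can translate the grid so that $X^*$ misses $\{1/2\le|\zeta|\le1\}\times t\ol Q$ for some small $t>0$. Deleting $\iota^{-1}(X^*)$ from a block, and restricting it to $z\in Q_{3/2}$, does not change its fundamental group. By Lemma \ref{lem:block}, each block therefore embeds in this smaller part of itself, by a map that equals $(\zeta,tz)$ on the collar and is conjugate by $\tau$ to $(\zeta,tz)$ near each inner port. These maps fit together to a self-embedding $J$ of $\ol H$. It is uniformly co-Lipschitz for $g_{j,l}$, and $\iota J(\ol H)$ stays at a uniform distance $\delta>0$ from $X^*$.

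\emph{Step 3.} For $|\zeta|\le7/8$ let $E_i(x)$ be the lift of $e_i(\iota J(x))$ to the neighborhood of $J(x)$ found in Step 1. These maps are $Cq^{1/d}$-co-Lipschitz and have disjoint images. They are injective. Indeed, if $E_i(x)=E_i(\tilde x)$, then $\iota J(x)=\iota J(\tilde x)$, and the two sheets over the same ball meet; so they coincide and $J(x)=J(\tilde x)$.

\emph{Step 4.} On the outermost collar $E_i(\zeta,z)=e_i(\zeta,tz)$, and $E_i$ maps all other points into $\{|\zeta|<5/8\}$. Hence the open set
\[
M=\big(\{5/8<|\zeta|<1\}\times Q_2\big)\setminus\bigcup_iE_i\big(\{|\zeta|\le3/4\}\times\ol Q\big)
\]
does not depend on $j$ or $l$. The deleted sets are tubular neighborhoods of surfaces and have small fibers, so a homotopy of loops in $\{0.7<|\zeta|<1\}\times Q_2$ can be pushed off them. Apply Lemma \ref{lem:annuli} in $M$ to redefine the $E_i$ on $\{3/4\le|\zeta|\le1\}\times\ol Q$, so that they remain disjoint embeddings and equal $(\zeta,f_i(z))$ near $|\zeta|=1$. This choice is made once for all $j$ and $l$, and it determines $C'$. Lemma \ref{lem:unknot}, applied in $\D\times Q_2$, now provides $\Psi$.
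\end{proof}

\section{Proof of Theorem \ref{main}}

Theorem \ref{main} will be assembled from the following statement about diffeomorphisms. Set $\Omega=(-4,4)^m$, and identify $\R^m$ with the boundary of the upper half-space $\R^n_+$.

\begin{theorem}\label{local}
Let $0<s<1$. There are diffeomorphisms $\varphi_k$ of $\R^m$, supported in $\Omega$, with $\sup_k[\varphi_k-\mathrm{id}]_s<\infty$, and numbers $M_k\to\infty$, with the following property. If $h$ is a homeomorphism of $\ol{\R^n_+}$ that equals $\varphi_k$ on $\Omega$ and lies in $W^{1,p}_{\rm loc}(\R^n_+)$ for some $p>n-2$, then
\[
\int_{h^{-1}(\Omega\times(0,1))}|Dh|^{n-2}\ge M_k .
\]
\end{theorem}

We fix $s$ until this theorem has been proved.

\subsection{H\"older functions on towers}
We regard $u\in C_c^\infty(Q,\R^m)$ as a function on $H$ that does not depend on $\zeta$. Define
\[
\E_{j,l}(u)=\inf_{\Psi\in\G}\,[u\circ\Psi]_s,
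\]
where the seminorm is taken with respect to $g_{j,l}$. The choice $\Psi=\mathrm{id}$ gives only a bound that is exponential in $j+l$. The heart of the paper is that a small proportion of clasp levels removes this growth.

\begin{proposition}\label{prop:key}
For all integers $N\ge2$, $A\ge1$ and every $u\in C^\infty_c(Q,\R^m)$ we have
\[
\sup_k\E_{2k,Ak}(u)<\infty .
\]
\end{proposition}

In this subsection $C$ depends only on $n$ and $N$. Fix $\chi\in C_c^\infty(\D,[0,1])$ with $\chi=1$ on $\{|\zeta|\le3/4\}$. We use repeatedly that $[f]_s\le\Lip f+2\sup|f|$.

\begin{lemma}\label{lem:replace}
Let $g,g'$ be tower metrics, with energies $\E,\E'$, and let $Z$ be a $C^1$-limit of elements of $\G$. Let $E_i:(H,g')\to(H,g)$ be finitely many $L$-co-Lipschitz embeddings with disjoint images, where $L\ge1$. Suppose that $u,u_i\in C_c^\infty(Q,\R^m)$, that $u\circ Z\circ E_i-u_i$ is constant for each $i$, and that $|\nabla(u\circ Z)|_g\le L'$ outside the images. Then
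\[
\E(u)\le2L^s\max\E'(u_i)+C\big(L'+\Lip u+L\max\Lip u_i\big).
\]
\end{lemma}

\begin{proof}
Given $\Psi_i\in\G$, let $\Psi\in\G$ equal $E_i\Psi_iE_i^{-1}$ on the $i$th image and the identity elsewhere. Then
\[
u\circ Z\circ\Psi=\Big(u\circ Z-\sum E_{i*}(\chi u_i)\Big)+\sum E_{i*}\big(u_i\circ\Psi_i-(1-\chi)u_i\big).
\]
On the $i$th image the first bracket is a constant plus $E_{i*}((1-\chi)u_i)$, and $g'$ is Euclidean on the support of $1-\chi$. So the size and the gradient of this bracket are bounded by the last term in the claim. Lemma \ref{lem:glue} applies to the second sum. Finally, $[u\circ Z\circ\Psi]_s$ is continuous under $C^1$-convergence of $Z$, and so it is at least $\E(u)$.
\end{proof}

Call $u$ \emph{invariant} if it depends only on $\max\{r,1\}$ and $y$.

\begin{lemma}\label{lem:rules}
For functions supported in a fixed compact subset of $Q$ the following hold. The constant $C'$ may depend on this set and on $\kappa$ or the $f_i$, but not on $j$, $l$ or the functions.
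\begin{enumerate}
\item If $u$ is invariant, then $\E_{j,l}(u)\le C\Lip u$.
\item If $\kappa$ is a collapse or a diffeomorphism of $Q$, then $\E_{j,l}(u)\le C\E_{j,l}(u\circ\kappa)+C'\Lip u$.
\item If $u$ does not depend on $v_1$ for $|v_1|\le1$, and $u_\pm=u(\pm|v_1|,v_2,y)$, then
\[
\E_{j+1,l}(u)\le2\max\E_{j,l}(u_\pm)+C\Lip u .
\]
\item Let $f_1,\dots,f_q:\ol Q\to Q_2$ be embeddings with disjoint images. If $u=u_0+\sum_{i\ge1}f_{i*}u_i$, where $u_0$ is invariant and constant on $Q_2$, then
\[
\E_{j,l}(u)\le Cq^{s/d}\max_{i\ge1}\E_{j,l}(u_i)+C'\max_{i\ge0}\Lip u_i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An invariant $u$ satisfies $u\circ\tau=u$ for all three maps $\tau$. Hence $|\nabla u|_{g_{j,l}}\le\Lip u$, which gives (1). For (3) use Lemma \ref{lem:replace} with $Z=\mathrm{id}$ and the isometric embeddings $\tau_\pm$.

The reflection of the last coordinate is an isometry of $g_{j,l}$ and so preserves $\E_{j,l}$. We may thus assume in (2) and (4) that all maps preserve orientation. Fix a diffeomorphism $R:H\to\{|\zeta|<3/4\}\times Q$ that moves only $\zeta$ and is the identity for $|\zeta|\le1/2$. It is $C$-co-Lipschitz for all tower metrics.

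In (2) the disk theorem reduces the case of a diffeomorphism to that of a collapse. Then Lemma \ref{lem:replace} applies to $Z(\zeta,z)=(\zeta,\kappa_{\chi(\zeta)}(z))$ and the single embedding $R$.

In (4) take $\Psi$ and $E_i$ from Lemma \ref{lem:pack}. Since $u_0$ is constant on $Q_2$, we have $u\circ\Psi=u_0+\sum E_{i*}u_i$. Apply Lemma \ref{lem:replace} to $Z=\Psi$ and the embeddings $E_i\circ R$. Outside their images the gradient is at most $\Lip u_0+C'\max\Lip u_i$.
\end{proof}

By (2) we may speak of the energy of a function on any manifold diffeomorphic to $\R^d$. A change of coordinates costs a factor $C$ and an additive term. Rule (3) then takes the following form. Let $\Sigma\subset\R^d$ be the image of a hyperplane under a diffeomorphism, and let $u$ be constant along the fibers of a bicollar of $\Sigma$. By uniqueness of collars there are coordinates in which (3) applies, and $u_\pm$ are the functions induced by $u$ on the doubles of the two sides of $\Sigma$. We call this \emph{folding along $\Sigma$}.

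\begin{proof}[\bf Proof of Proposition \ref{prop:key}]
We shall see that two folds cut a function into about $K^d$ pieces with Lipschitz constant about $1/K$, together with invariant remainders. Rule (4) separates the pieces at the price $K^s$, and we gain a factor $K^{s-1}$.

Use the coordinates $(\theta,w)\in(\R/\Z)\times\R^{d-1}$, $w_1>-5$, for the point
\[
\big((5+w_1)e^{2\pi i\theta},w_2,\dots,w_{d-1}\big)\in\R^d .
\]
Thus $\R^d$ is a half-space spun about its boundary, and the sets $\{|w|\le t\}$, $t\le4$, are solid tori. Let $\mathcal F(b)$ be the class of smooth functions
\begin{equation}\label{state}
u=\gamma(|w|)+\beta(\theta,w)
\end{equation}
such that $\gamma$ is constant on $[0,3]$ and zero on $[4,\infty)$, $\beta$ vanishes for $|w|\ge1$, $\Lip\beta\le1$ and $\Lip\gamma\le b$. Let $K\ge10$ be an even integer and $u\in\mathcal F(b)$. The collapses, hypersurfaces and coordinates chosen below depend on $K$ but not on $u$. We write $C_K$ for constants that depend also on $K$.

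\emph{Step 1: a sweep by small bumps.} Take a partition of unity on $\{|w|\le2\}$ with at most $CK^{d-1}$ members, bounded overlap and gradients at most $CK$, each member being supported in a ball of radius $1/K$ that meets $\{|w|\le2\}$. Repeat this list $K$ times to get $\psi_1,\dots,\psi_q$. Then $q$ is even and $q\le CK^d$. Set $\rho_i=K^{-1}(\psi_1+\dots+\psi_i)$. On $\{|w|\le2\}$ we have $\rho_0=0$, $\rho_q=1$ and $|\nabla\rho_i|\le C$.

Fix a nondecreasing $\eta:[0,1]\to[0,1]$ that is $0$ near $0$ and $1$ near $1$. For $|w|\le1$ and $t\in[0,1]$ define
\[
\kappa\Big(\frac{i-1+t}q,w\Big)=\big(\rho_{i-1}(w)+K^{-1}\eta(t)\psi_i(w),\,w\big),
\]
and interpolate linearly to the identity in $1<|w|<2$. This map is monotone in $\theta$, so it is a collapse. We have $u\circ\kappa=\gamma(|w|)+\beta\circ\kappa$, and $\beta\circ\kappa$ does not depend on $\theta$ near the values $\theta=i/q$.

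\emph{Step 2: the first fold.} Write $w=(w',w_{d-1})$. In the cylinder with coordinates $(\theta,w_{d-1})$, take the serpentine closed curve formed by the segments $\{i/q\}\times[-3/2,3/2]$, joined alternately above and below within $|w_{d-1}|<2$. It is isotopic to the circle $w_{d-1}=0$. Perform this isotopy on the slices with $|w'|\le3/2$, and phase it out before $|w'|=2$. It carries the hyperplane $\{w_{d-1}=0\}$ to a hypersurface $\Sigma$, and it is supported in $\{|w|<3\}$.

The function $u\circ\kappa$ is constant along a bicollar of $\Sigma$. We use the $\theta$-direction where $|w|\le1$ and directions tangent to the level sets of $|w|$ where $|w|\ge3$; in between the function is constant. Fold along $\Sigma$. Each double is again $\R^d$, with the function $\gamma(|w|)$ outside the solid torus $\{|w|<3\}$.

The rectangle between two consecutive segments, together with the tip cut off by the arc that joins them, is a tooth. The teeth belong alternately to the two sides of the curve. The double of a tooth is a disk. In it the doubled rectangle is an annulus, whose angular coordinate is the doubled $\theta$-interval and whose radial coordinate is $\pm w_{d-1}$. Multiplying by $\{|w'|\le3/2\}$ we get a $d$-ball. So each of the two doubled functions is $\gamma(|w|)$ plus $q/2$ functions supported in disjoint balls in $\{|w|<3\}$. In suitable spinning coordinates on its ball, the function from the $i$th tooth is
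\[
\beta_i(\theta,w)=\beta\big(\rho_{i-1}(w)+K^{-1}\tilde\eta(\theta)\psi_i(w),\,w\big),
\]
where the fixed function $\tilde\eta$ is the double of $\eta$. It vanishes for $|w|\ge1$ and satisfies
\begin{equation}\label{leaf}
\Lip\beta_i\le C,\qquad|\partial_\theta\beta_i|\le C/K,\qquad\partial_\theta\beta_i=0\ \text{ outside a ball }\{|w-w^i|<1/K\}.
\end{equation}

\emph{Step 3: separation.} Since $d\ge4$, the function $\gamma(|w|)$ is also invariant under rotations in the plane $(w_{d-2},w_{d-1})$. The axis of these rotations contains the circle $\{w=0\}$. Move the balls of Step 2 away from this axis within $\{|w|<3\}$, and collapse a thin tube about the axis radially. Now choose a product diffeomorphism $Q\to\R^d$ that takes the level curves of $r$ in $\{r\ge1\}$ to orbits of the rotations, takes $\{r\le2\}$ into the tube, and takes $Q_2$ into a small neighborhood of a point of the circle. In these coordinates the first summand is invariant. It is constant on a connected open set that contains both $Q_2$ and the balls, and we move the balls into $Q_2$ within this set. By Steps 1 and 2 and rule (4),
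\begin{equation}\label{first}
\E_{j+2,l}(u)\le CK^s\max_i\E_{j+1,l}(\beta_i)+C_K(1+b).
\end{equation}

\emph{Step 4: the second fold.} Fix $i$ and put $\omega=K(w-w^i)=(\omega',\omega_{d-1})$. Let $V$ be a fixed smooth convex half-cylinder with a rounded cap, which contains $\{|\omega|\le3/2\}$ and equals $\{|\omega'|\le2\}$ where $\omega_{d-1}\ge0$. Let $\kappa'$ first collapse the normal segments of a thin bicollar of $\partial V$, and then pinch each cross-section of $V$ with $\omega_{d-1}\ge3$ to its center. We choose $\kappa'$ independent of $K$ in the coordinates $\omega$, equal to the identity on $\{|\omega|\le1\}$, and preserving $\omega_{d-1}$ where this is positive. We phase it out above $w_{d-1}=4$, where $\beta_i$ vanishes. Acting trivially on $\theta$, it is a collapse of $\R^d$.

Let $\Sigma'$ be a spun hypersurface that equals $(\R/\Z)\times\partial V$ for $w_{d-1}\le3$ and then flares out to the hyperplane $\{w_{d-1}=4\}$. Fold $\beta_i\circ\kappa'$ along $\Sigma'$. Both doubles are again spun half-spaces.

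The side that does not contain $V$ is mapped by $\kappa'$ outside $\{|\omega|<1\}$. By \eqref{leaf} the function on its double does not depend on $\theta$, and it vanishes near the spinning axis. So it is invariant in suitable coordinates, and its energy is at most $C_K$.

On the other side, the double of $V\cap\{w_{d-1}\le3\}$ is a $(d-1)$-ball. Parametrize it by $\{|w|\le4\}$. We let $\{|w|\le1\}$ correspond to the double of $V\cap\{\omega_{d-1}\le3\}$ by a diffeomorphism independent of $K$, and we let the larger spheres correspond to doubled cross-sections. By the disk theorem we may take this ball to be in standard position in the half-space. By \eqref{leaf}, the function has Lipschitz constant at most $C/K$ for $|w|\le1$, and it depends only on $|w|$ for $|w|\ge1$. Finally apply a fixed radial collapse of the shell $1\le|w|\le3$ onto $|w|=1$. The result has the form \eqref{state}, with $\Lip\beta\le C/K$ and $\Lip\gamma\le C_K$. These bounds do not involve $b$. Hence there is $b_K$ such that the result lies in $(C/K)\mathcal F(b_K)$.

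\emph{Step 5: iteration.} Take $b=b_K$, and let $a_j$ be the supremum of $\E_{j,l}$ over $\mathcal F(b_K)$. By \eqref{first} and Step 4,
\[
a_{j+2}\le CK^{s-1}a_j+C_K .
\]
Let $L_0\ge1$ be a Lipschitz constant of $\tau_0$ on $\ol H$. The choice $\Psi=\mathrm{id}$ gives $a_0\le C_KL_0^{\,l}$. Choose $K$ with $CK^{s-1}\le\frac12L_0^{-A}$. For $l=Ak$ we obtain $a_{2k}\le3C_K$. In suitable coordinates any given $u$ is supported in $\{|w|<1\}$, and it is then a multiple of a member of $\mathcal F(b_K)$. This proves the proposition.
\end{proof}

\subsection{Winding a tower into a cube}
Now write the points of $\R^m$ as $x=(x',x'')\in\R^3\times\R^{m-3}$, and call $x_m$ the height. Let $\Pi$ be the projection onto the first two coordinates, and let $I=(-1,1)$. Fix a closed disk with two holes $D\subset I^2$. Set $U=D\times[-1/2,1/2]$, and fix a small ball $U_0$ in its interior. We denote the standard generators of $\pi_1U=\pi_1D$ also by $\ga,\gb$. Self-embeddings of $U$ act on $U\times\R^{m-3}$ through the first factor.

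\begin{lemma}\label{lem:solenoid}
There is an absolute constant $C_0\ge1$ such that for every $N$ there is an untwisted $C_0\sqrt N$-co-Lipschitz embedding $S_W:U\to\operatorname{int}U$ that is the identity on $U_0$ and induces $\ga\mapsto\ga^N$, $\gb\mapsto\gb^N$.
\end{lemma}

\begin{proof}
Fix disjoint solid tori in $U\setminus U_0$ that go around the two holes. In a cross-section of each, list $N+1$ points of a square lattice of mesh $c/\sqrt N$ along a serpentine path. Let an arc run $N$ times around the torus, passing from each point to the next during one turn. Lead its ends to a fixed ball around $U_0$. We obtain two arcs of bounded curvature with disjoint tubes of radius $c'/\sqrt N$. Stretch the two $1$-handles of $U$ along these tubes, tapering them at the ends and adding a full twist if necessary.
\end{proof}

Put $\Lambda=\lceil C_0\sqrt N\rceil$. As $s<1$, we can now fix $N$ so that
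\begin{equation}\label{N}
N\ge4\Lambda^{2s}.
\end{equation}
Choose also an untwisted embedding $S_B:U\to\operatorname{int}U$ that is the identity on $U_0$ and induces $\ga\mapsto\gc$, $\gb\mapsto\ga\gc\ga^{-1}$. These two elements do not commute, so $S_B$ is injective on $\pi_1U$.

Let $U^*=\operatorname{int}U\times I^{m-4}$. For $\gx\in\{\ga,\gb\}$ choose an embedding $\Sp^1\times\ol Q\to U^*$ in the class $\gx$ whose core passes over $U_0$. Extend it to the map $p_\gx$ that sends $(t\zeta,z)$, $|\zeta|=1$, to the image of $(\zeta,z)$ placed at height $t-1$. We choose the framing so that $p_\gx$ is untwisted.

\begin{lemma}\label{lem:wind}
For all $j,l\ge0$ and $\gx\in\{\ga,\gb\}$ there is an embedding $F^\gx_{j,l}:\ol H\to I^{m-1}\times[-j-l-1,0]$ that equals $S_W^lS_B^j\,p_\gx$ near the outer port and has negative height elsewhere. Moreover there is $C_1\ge1$, independent of $j$ and $l$, such that
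\[
|\xi|_{g_{j,l}}\le C_1^{j+1}\big(\Lambda^l|\xi'|+|\xi''|\big)\qquad\text{whenever }DF^\gx_{j,l}\,\xi=(\xi',\xi'').
\]
\end{lemma}

\begin{proof}
Let $\mathbf e$ be the last unit vector, and let $\sigma_\pm$ replace $x_4$ by $(x_4\pm1)/2$. The maps $\sigma_\pm$ commute with $S_W$ and $S_B$. Lemma \ref{lem:block} gives the following proper embeddings.
\begin{itemize}
\item $F^\gx_{0,0}$ of $P_C$ in $I^{m-1}\times(-1,0)$, equal to $p_\gx$ near the port.
\item $E^\gx_W$ of $P_W$ in $U^*\times(-1,0)$, equal to $S_Wp_\gx$ near the outer port and to $p_\gx\tau_0^{-1}-\mathbf e$ near the inner port.
\item $E^\gx_B$ of $P_B$ in $U^*\times(-1,0)$, equal to $S_Bp_\gx$ near the outer port, and to $\sigma_+p_\ga\tau_+^{-1}-\mathbf e$ and $\sigma_-p_\gb\tau_-^{-1}-\mathbf e$ near the inner ports.
\end{itemize}
For the last one we use that $S_B$ sends both generators to conjugates of $\gc$. Define recursively
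\begin{align*}
F^\gx_{0,l}&=S_W^{l-1}E^\gx_W\ \text{ on }P_W,&F^\gx_{0,l}\tau_0&=F^\gx_{0,l-1}-\mathbf e,\\
F^\gx_{j,l}&=S_W^lS_B^{j-1}E^\gx_B\ \text{ on }P_B,&F^\gx_{j,l}\tau_+&=\sigma_+F^\ga_{j-1,l}-\mathbf e,\quad F^\gx_{j,l}\tau_-=\sigma_-F^\gb_{j-1,l}-\mathbf e .
\end{align*}
The formulas agree near the inner ports. Different pieces have disjoint images, since they are separated by the height or by the coordinate $x_4$. On each block the map is a fixed embedding followed by at most $j$ factors $S_B$, at most $l$ factors $S_W$, at most $j$ factors $\sigma_\pm$, and a translation. This gives the estimate.
\end{proof}

Fix an integer $A$ with $2^A\ge C_1^4$. For $k\ge1$ put
\[
j=2k,\qquad l=Ak,\qquad L=\Lambda^l,\qquad B_k=(j+l+1)\,C_1^{j+1},\qquad\sigma=(B_kL^s)^{-1}.
\]
From here on the constants $C,c>0$ may depend on $n$ and $s$, but not on $k$. By \eqref{N} and the choice of $A$,
\begin{equation}\label{gain}
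N^l\sigma^2\ge\frac{2^l}{C_1^2(j+l+1)^2}\longrightarrow\infty .
\end{equation}
Since $N^l\le L^2$, this also gives $\sigma L\ge1$ for large $k$. We consider only such $k$.

\begin{lemma}\label{lem:diffeo}
There are diffeomorphisms $\Theta_k$ of $\R^m$ supported in $\Omega_0=(-2,2)^m$, and a solid torus $Y\subset\Omega_0$ independent of $k$, such that
\begin{enumerate}
\item $|\Theta_k(x)-\Theta_k(\tilde x)|\le CB_k\big(L|x'-\tilde x'|+|x''-\tilde x''|\big)^s$ for $x,\tilde x\in\ol{\Omega_0}$;
\item $\Pi\circ\Theta_k^{-1}$ maps $Y$ into $D$, and it maps the core of $Y$ to a loop in the class $\mathsf v_k(\ga^{N^l},\gb^{N^l})$, where $\mathsf v_k$ is a nontrivial reduced word.
\end{enumerate}
\end{lemma}

\begin{proof}
Compress the negative heights of $F^\ga_{j,l}$ into $[-1,0]$, leaving the heights near $0$ unchanged. Extend the result to $\hat H=\{|\zeta|\le3/2\}\times\ol Q$ by the formula $S_W^lS_B^jp_\ga$. We get an embedding $F_k:\hat H\to[-1,1]^m$. It is $CB_k$-co-Lipschitz into the metric $L^2|dx'|^2+|dx''|^2$, where $\hat H\setminus H$ carries the Euclidean metric.

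The face $\{|\zeta|=3/2\}$ is mapped to height $1/2$. Choose a small half-ball in $\{|\zeta|>4/3\}$ that is centered on this face and is mapped over $U_0$. There $F_k$ does not depend on $k$. Redefine $F_k$ on it, independently of $k$, as follows. Push it vertically out of $[-1,1]^m$, and then let it swell outside this cube until it covers a neighborhood of $\Sp^m\setminus\Omega_0$, where $\Sp^m=\R^m\cup\{\infty\}$. Now $F_k:\hat H\to\Sp^m$ is an embedding. There is a closed ball $B_*$ in the interior of $\hat H\cap\{|\zeta|>4/3\}$ on which $F_k$ does not depend on $k$, and whose image contains a neighborhood of $\Sp^m\setminus\Omega_0$.

Extend $F_k|_{B_*}$ to a diffeomorphism $\Gamma_0$ of $\Sp^m$. Let $Y_0$ be a thin solid torus about $\{|\zeta|=5/4\}\times\{0\}$, and put $Y=\Gamma_0(Y_0)$. Consider two collapses that fix $B_*\cup Y_0$. The first moves only $\zeta$, is supported in $\{|\zeta|<9/8\}$, and collapses each disk $\ol\D\times\{z\}$, $z\in\ol Q$, to its center. The second collapses the complement of a slightly smaller copy of $\hat H$ to a point. Apply them in this order, followed by $\Gamma_0$. We obtain a smooth family $\Gamma_t$, consisting of diffeomorphisms for $t<1$, with $\Gamma_t=\Gamma_0$ on $B_*\cup Y_0$. The map $\Gamma_1$ equals a constant $y_0$ outside a compact subset of the interior of $\hat H$. On $H$ it equals $y_0+u(z)$ for some $u\in C_c^\infty(Q,\R^m)$.

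By Proposition \ref{prop:key} there are $\Psi_k\in\G$ with $[u\circ\Psi_k]_s\le C$ for the metric $g_{j,l}$. Extend $\Psi_k$ to $\hat H$ by the identity, and use the disk theorem to extend $\Psi_kF_k^{-1}$ to a diffeomorphism $G_k$ of $\Sp^m$. Each $\Gamma_tG_k$ is the identity on $F_k(B_*)$. On $\ol{\Omega_0}$ the map
\[
\Gamma_1G_k-F_{k*}\big(u\circ\Psi_k-(1-\chi)u\big)
\]
is bounded by $C$, and its gradient in the metric $L^2|dx'|^2+|dx''|^2$ is at most $CB_k$. By Lemma \ref{lem:glue}, $\Gamma_1G_k$ therefore satisfies (1). So does the diffeomorphism $\Theta_k=\Gamma_tG_k$, if $t=t_k<1$ is close enough to $1$.

Finally $\Theta_k^{-1}\Gamma_0=F_k=S_W^lS_B^jp_\ga$ on $Y_0$. This gives (2) with $\mathsf v_k=(S_B^j)_*\ga\ne1$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:word}
Let $\mathsf v\ne1$ be an element of the free group on $\ga,\gb$. If $\mathsf v(\ga^M,\gb^M)$ is a product of $J$ conjugates of $\ga^{\pm1},\gb^{\pm1}$, then $J\ge M/\pi$.
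\end{lemma}

\begin{proof}
Free groups are residually finite. So there are permutation matrices $T_1,T_2$ with $\|\mathsf v(T_1,T_2)-\mathrm{Id}\|\ge1$. They have unitary $M$th roots within $\pi/M$ of the identity in operator norm. Send $\ga,\gb$ to these roots. Then $\mathsf v(\ga^M,\gb^M)$ goes to $\mathsf v(T_1,T_2)$, while a product of $J$ conjugates of the generators and their inverses goes to a matrix within $J\pi/M$ of the identity.
\end{proof}

We also need a classical fact, see \cite{MM,HK}. Let $f$ be a continuous $W^{1,p}_{\rm loc}$-map from an open subset of $\R^{n-2}$ to $\R^{n-2}$, where $p>n-2$. Then $f$ is differentiable almost everywhere, maps null sets to null sets, and satisfies $\int\#f^{-1}(y)\,dy=\int|J_f|$. Consequently, for almost every $y$, it is differentiable with nonzero Jacobian at all points of $f^{-1}(y)$.

\begin{proof}[\bf Proof of Theorem \ref{local}]
Divide $\Omega_0$ into $L^{m-3}$ congruent boxes by cutting each $x''$-direction into $L$ parts. Let $T_\nu$ be the affine map of $\Omega_0$ onto the $\nu$th box that fixes $x'$ and scales $x''$ by $1/L$. Let $\tilde\Theta_k$ be $T_\nu\Theta_kT_\nu^{-1}$ on that box and the identity outside $\Omega_0$. Choose a diffeomorphism $\Phi_k$ supported in $\Omega$, with $\Lip\Phi_k\le C$, that equals $(\sigma x',x'')$ on $\Omega_0$. Define
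\[
\varphi_k=\Phi_k\circ\tilde\Theta_k .
\]
By Lemma \ref{lem:diffeo}(1), the $s$-H\"older seminorm of $\varphi_k$ on each box is at most $C(\sigma+L^{-1})B_kL^s\le C$. Since $\varphi_k-\Phi_k$ vanishes on the boundaries of the boxes and outside $\Omega_0$, we get $[\varphi_k-\mathrm{id}]_s\le C$.

Span the core of $Y$ by an embedded disk in $\Omega_0\times[0,1)$, and take a thin tubular neighborhood
\[
\Xi:\ol\D\times\ol B\to\Omega_0\times[0,1),\qquad B=B(0,1)\subset\R^{n-2}.
\]
We arrange that $\Xi$ meets $\R^m$ exactly along $\Sp^1\times\ol B$, and that it maps this set into $Y$. Let $A_\nu$ be the affine map $(\Phi_kT_\nu)\times\mathrm{id}_\R$ on $\Omega_0\times\R$. Given $h$ as in the theorem, the open sets
\[
O_\nu=h^{-1}A_\nu\Xi(\D\times B)
\]
are disjoint and lie in $h^{-1}(\Omega\times(0,1))$. Fix $\nu$, and let $f:O_\nu\to B$ be the $B$-component of $\Xi^{-1}A_\nu^{-1}h$. Let $J_f$ be the Jacobian of $f$ with respect to the last $n-2$ variables. The singular values of the linear part of $A_\nu^{-1}$ are $L$ ($m-3$ times), $\sigma^{-1}$ (three times) and $1$. Since $L\ge\sigma^{-1}\ge1$ and $n-2=m-1$, we have
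\begin{equation}\label{jac}
|J_f|\le CL^{m-3}\sigma^{-2}|Dh|^{n-2}.
\end{equation}

We claim that $\int_{O_\nu}|J_f|\ge cN^l$. We may assume that this integral is finite. By Fubini's theorem, choose points $x_\ga,x_\gb$ in the two holes of $D$ such that $f$ is in $W^{1,p}_{\rm loc}$ on the slices $O_\nu\cap\Pi^{-1}(x_\ga)$ and $O_\nu\cap\Pi^{-1}(x_\gb)$, and the integrals of $|J_f|$ over them are at most $C\int_{O_\nu}|J_f|$. By the fact recalled above, some $y\in B$ has in total
\[
J\le C\int_{O_\nu}|J_f|
\]
preimages in the two slices, and at each of them the restriction of $f$ to the slice has local degree $\pm1$.

As $h$ is a homeomorphism, $\Delta=h^{-1}A_\nu\Xi(\ol\D\times\{y\})$ is a topological disk. By Lemma \ref{lem:diffeo}(2), $\Pi$ maps $\partial\Delta$ to a loop in $D$ in the class $\mathsf v_k(\ga^{N^l},\gb^{N^l})$. The map $\Pi|_\Delta$ takes the values $x_\ga,x_\gb$ at exactly the $J$ points found above. Its local degree at each of them is $\pm1$. To see this, compute the local degree of $(\Pi,f):O_\nu\to\R^n$ at such a point in two ways. In Euclidean coordinates $\Pi$ is a projection, so the degree is that of $f$ on the slice. In the coordinates $h^{-1}A_\nu\Xi$ the map $f$ is a projection, so the degree is, up to sign, that of $\Pi|_\Delta$.

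Remove small disks about the $J$ points from $\Delta$. What remains is a planar surface, mapped by $\Pi$ into $\R^2\setminus\{x_\ga,x_\gb\}$. Hence $\mathsf v_k(\ga^{N^l},\gb^{N^l})$ is a product of $J$ conjugates of $\ga^{\pm1},\gb^{\pm1}$. Lemma \ref{lem:word} gives $J\ge N^l/\pi$, and the claim follows.

Now use \eqref{jac} and sum over the $L^{m-3}$ boxes. We obtain
\[
\int_{h^{-1}(\Omega\times(0,1))}|Dh|^{n-2}\ge cN^l\sigma^2=:M_k,
\]
and $M_k\to\infty$ by \eqref{gain}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $s_i\uparrow1$, and let $C_i$ be the bound on the seminorms in Theorem \ref{local} for $s=s_i$. Choose cubes $\Omega_i=x_i+r_i\Omega$ with disjoint closures and diameters at most $1$, converging to the origin, such that $C_ir_i^{1-s_i}\le1$. Then choose $k_i$ so that the corresponding lower bound satisfies $r_i^nM_{k_i}\ge i$. On $\Omega_i$ set
\[
\varphi(x)=x_i+r_i\varphi_{k_i}\big((x-x_i)/r_i\big),
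\]
using the sequence for $s_i$, and let $\varphi$ be the identity elsewhere. This is a homeomorphism of $\R^m$, and a diffeomorphism outside the origin.

Let $s<1$. When $s_i\ge s$, the map $\varphi-\mathrm{id}$ has $s$-H\"older seminorm at most $1$ on $\Omega_i$. It is smooth on the finitely many other cubes, and it vanishes on the boundaries of all cubes. So it is $s$-H\"older continuous.

Transfer $\varphi$ to $\Sp^{n-1}$ by a M\"obius map of $\R^n_+$ onto $\B$. Then (1) holds, since $s$-H\"older continuity with $s>1-1/p$ implies \eqref{trace}. A map $h$ as in (2) corresponds to a homeomorphism of $\ol{\R^n_+}$. By Theorem \ref{local} and scaling, the integral of $|Dh|^{n-2}$ over $h^{-1}(\Omega_i\times(0,r_i))$ is at least $i$. All these sets and their images lie in one compact subset of $\ol{\R^n_+}$, on which the M\"obius map is bi-Lipschitz. This proves (2).
\end{proof}

\section{Examples}

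In the first two examples $n\ge7$ and $\varphi$ is the map of Theorem \ref{main}.

\begin{example}\label{ex:weight}
Let $p>n-2$, $-1<\alpha<\frac p{n-2}-1$ and $\lambda\in\R$. Then $I_1(p,\alpha,\lambda,\cdot)$ and $I_2(p,\alpha,\lambda,\cdot)$ are finite for the harmonic extension of $\varphi$. Both are infinite for every homeomorphic extension in $W^{1,1}_{\rm loc}(\B,\R^n)$, and in particular for every diffeomorphic one.
\end{example}

\begin{proof}
The gradient of the harmonic extension is at most $C_s\delta^{s-1}$ for every $s<1$. This gives the first claim, because $\alpha>-1$. Suppose that one of the two energies is finite for a homeomorphic extension $h$. To absorb the logarithm, decrease $p$ and increase $\alpha$ slightly, keeping the assumed inequalities. Then $\int_\B|Dh|^p\delta^\alpha<\infty$, and so $h\in W^{1,p}_{\rm loc}$. By H\"older's inequality,
\[
\int_\B|Dh|^{n-2}\le\Big(\int_\B|Dh|^p\delta^\alpha\Big)^{\frac{n-2}p}\Big(\int_\B\delta^{-\frac{\alpha(n-2)}{p-n+2}}\Big)^{1-\frac{n-2}p}<\infty .
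\]
This contradicts Theorem \ref{main}.
\end{proof}

\begin{example}\label{ex:dist}
The map $\varphi^{-1}$ has no homeomorphic extension $f\in W^{1,n}_{\rm loc}(\B,\R^n)$ of finite distortion whose inner distortion $K_I=|\operatorname{adj}Df|^n/J_f^{\,n-1}$ is integrable over $\B$.
\end{example}

\begin{proof}
By \cite{AIMO}, the inverse of such a homeomorphism lies in $W^{1,n}(\B,\R^n)$. It would be an extension of $\varphi$, which Theorem \ref{main} excludes.
\end{proof}

\begin{example}\label{ex:radial}
If a homeomorphism $\psi$ of $\Sp^{n-1}$ is Lipschitz, or lies in $W^{1,p}$, then it has a homeomorphic extension with the same regularity. So the value $s=1$ cannot be included in Theorem \ref{main}(1).
\end{example}

\begin{proof}
The map $h(x)=|x|\,\psi(x/|x|)$ is a homeomorphism of $\ol\B$, and $|Dh(x)|\le1+|D\psi(x/|x|)|$ almost everywhere.
\end{proof}

\end{document}
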